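\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}_F}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\vect}{\mathrm{vec}}

\title{The stable twisted trace formula and Euler products:\\
the groups $F_4$, $GSp(8)$ and $GSp(10)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper has two aims. The first is the meromorphic continuation of
certain Euler products that Langlands' method of constant terms does not
reach. The second is a part of the finiteness question raised by M\oe glin
and Waldspurger in \cite[X.8.4]{MW}. Both will be derived from their
spectral stabilisation of the twisted trace formula.

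Let $F$ be a number field and $G$ a connected reductive group over $F$. Let
$\pi$ be an automorphic representation of $G(\A)$ and $\chi$ an id\`ele
class character. Let $V$ be a finite set of places, containing the
archimedean ones, outside which all these objects are unramified.

\begin{thm}\label{thmA}
The Euler product $L^V(s,\pi,r\otimes\chi)$ has a meromorphic continuation
to $\C$ in each of the following cases.

(i) $G$ is any form of $F_4$, and $r$ is the representation of dimension
$26$.

(ii) $G$ is an inner form of $GSp(2n)$ with $n\leq5$, and $r$ is the spin
representation, of dimension $2^n$.

(iii) $G$ is an inner form of $GSp(12)$, $r$ is the spin representation, and
the Satake parameters of $\pi$ in the representation of dimension $13$ are
almost everywhere those of a cuspidal representation of $GL(13)$.
\end{thm}

We do not assume that $\pi$ is generic, tempered or cohomological, and there
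is no condition at any place. In particular, the spinor $L$-function of
every Siegel eigenform of genus $4$ or $5$, of any weight and level, is
meromorphic on $\C$. The proof also gives the continuation of the products
of degree $32$ for $GSp(8)\times GL(2)$.

The question of \cite[X.8.4]{MW} concerns the part $\pi^G_{disc,\nu}(c^V)$
of the discrete part of the trace formula with infinitesimal character $\nu$
and Hecke eigenvalues $c^V$. It asks whether this has finite length, and
whether the same is true of its sum over all $\nu$. We settle the dependence
on $\nu$ for the following groups.

\begin{thm}\label{thmB}
Let $G$ be an inner form of a split group with connected centre and with no
simple factor of type $E_8$. The automorphic representations of $G(\A)$ that
have given Satake parameters at almost all places have only finitely many
infinitesimal characters. Their number is bounded in terms of $[F:{\mathbb
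Q}]$ and the root datum of $G$.
\end{thm}

For these groups the two forms of the question are therefore equivalent.
Moreover, the vectors of $\oplus_\nu\pi^G_{disc,\nu}(c^V)$ of any given level
lie in finitely many irreducible constituents.

Langlands \cite{L1} continued $L^V(s,\pi,r)$ when $G$ is a Levi subgroup of
a larger group and $r$ occurs in the nilradical of the dual parabolic
subalgebra. This gives a nontrivial $r$ for every simple type except $G_2$,
$F_4$ and $E_8$. It gives the spin representation of $GSp(2n)$ only for
$n\leq3$. The group $G_2$ was treated by Segal \cite{Se}, following his work
with Gurevich. For $F_4$, $GSp(8)$ and $GSp(10)$ there are Rankin--Selberg
integrals (\cite{GR}, \cite{BG}). They need a Whittaker model, which
holomorphic Siegel forms and forms on anisotropic groups do not have. Kret
and Shin \cite{KS} continue spin $L$-functions in any rank by potential
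automorphy, for cohomological representations satisfying a regularity
condition and a Steinberg condition. For parameters of Ramanujan type on the
split group, the work of Xu \cite{X} offers another approach to (ii) and
(iii). In genus $3$, Chenevier and Gan \cite{CG} construct the lifting to
$GL(8)$. For a Levi subgroup, Theorem \ref{thmB} follows from Langlands'
functional equation alone. Its new content concerns $F_4$, $G_2$ and the
inner forms that are not Levi subgroups.

In outline the argument is as follows. The dual groups $F_4$ and
$GSpin(2n+1)$ are the fixed points of an automorphism of $E_6$ and of
$GSpin(2n+2)$. The representation of dimension $27$ of $E_6$ is on
Langlands' list, and so are the half-spin representations for $n\leq6$. Let
$\tilde G^+$ be the corresponding twisted space. For fixed Hecke
eigenvalues, the stabilisation is an identity
$$
I^{\tilde G^+}(f)=i(\tilde G^+,{\bf G})\,S^{G}(f^{\bf G})
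+\sum_{{\bf G}'\neq{\bf G}}i(\tilde G^+,{\bf G}')\,S^{G'}(f^{{\bf G}'}).
\eqno(1)
$$
To transfer $\pi$ to $G^+$ one must exclude cancellation on the right. Gan
\cite{Gan}, whose use of triality is the closest model for what follows,
does this with a discrete series component. We do not exclude cancellation.
If it occurs, the same Hecke eigenvalues appear on a smaller group, and for
an Euler product this is as useful as a transfer. We then repeat the
argument on the smaller group.

Two things make this work. First, repeated passage to endoscopic groups
produces non-split groups, and an individual Euler product cannot be
recovered after a base change that splits them. We avoid these groups by
using the refinement of the stabilisation under the adjoint group
\cite[X.8.2]{MW}. Its component for the trivial character involves only
split data, and it retains the positivity that we need. Second, the process
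must end on Langlands' list. For $GSp(10)$ it does not do so automatically:
one meets a triple product for $GL(2)\times GL(4)\times GL(4)$. We show that
such a term can cancel only when one of its factors is not cuspidal
(\ref{degenerate}).

The stabilisation in \cite{MW} rests on two fundamental lemmas in large
residual characteristic. The one for the spherical Hecke algebra is proved
in \cite{LMW}. The proof of the twisted weighted one, begun by Waldspurger
and by Chaudouard and Laumon \cite{CL}, is completed in the preprint
\cite{HD} of Halleck-Dub\'e. Our theorems depend on that preprint through
the stabilisation, and on no other unpublished result.

We do not answer the finiteness question in full. The method says nothing
about $E_8$, and it does not bound the ramification at the finite places of
$V$. Nor do we prove a functional equation relating $s$ and $1-s$. The
equation that we obtain is the weaker one written in \ref{good}.

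\tableofcontents

\section{General notation}

Reductive groups are connected. If $\hat H$ is a complex reductive group,
$H$ denotes the split $F$-group dual to it. A \emph{system} for $\hat H$ is
a pair $x=(c,\nu)$ of the following kind. The family $c=(c_v)$ consists of
semisimple conjugacy classes of $\hat H$, given for almost all finite places
$v$. Two families are identified if they agree almost everywhere. The family
$\nu=(\nu_\tau)$ consists of semisimple conjugacy classes in the Lie algebra
of $\hat H$, indexed by the embeddings $\tau:F\to\C$. Homomorphisms of
complex groups carry systems to systems. For general linear groups we thus
have direct sums, tensor products and duals of systems. An id\`ele class
character is viewed as a system for $GL(1)$.

An automorphic representation of an inner form of $H$ defines a system,
through its Satake parameters and its infinitesimal character. We call $x$
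\emph{automorphic} if it is the system of an automorphic representation of
the split group $H$. We call $x$ \emph{subautomorphic} if it is the image of
an automorphic system of a reductive subgroup of $\hat H$ of maximal rank.
If this subgroup can be chosen different from $\hat H$, we say that $x$
\emph{comes from a proper subgroup}.

By \cite{L2}, the automorphic representations are the constituents of the
representations induced from cuspidal representations of Levi subgroups. So
a subautomorphic system either comes from a proper subgroup or is the system
of a cuspidal representation of $H$. For $GL(N)$, every subautomorphic
system is automorphic, and it is a direct sum of cuspidal systems. These are
uniquely determined by its Satake parameters \cite{JS}. A system for a
product of groups is subautomorphic if and only if its components are.

We write $[m]$ for the standard representation of ${\mathfrak{sl}}(m)$ or of
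$GL(m)$. We write $S_n$ for the spin representation of type $B_n$, and
$S_n^\pm$ for the half-spin representations of type $D_n$. Thus $S_1=[2]$,
and $S_2$ is the standard representation of ${\mathfrak{sp}}(4)$. The
representations $S_1^\pm$, $S_2^\pm$, $S_3^\pm$ are, on the simple factor
that acts, $[1]$, $[2]$, $[4]$ or their duals. The projection of $GSpin(N)$
to $SO(N)\subset GL(N)$ is denoted by $\vect$. Tensor products of
representations are external unless the contrary is stated.

\section{Changes of group}

\subsection{Normal homomorphisms}

\begin{lem}\label{normal}
Let $\eta:\hat H\to\hat H'$ be a homomorphism whose image contains the
derived group of $\hat H'$.

(i) The image of a subautomorphic system is subautomorphic.

(ii) If $\eta$ is surjective and its kernel is a central torus, every
subautomorphic system of $\hat H'$ is the image of a subautomorphic system
of $\hat H$.
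\end{lem}

The map $\eta$ is dual to an $F$-homomorphism $H'\to H$ with normal image.
In an automorphic representation of $H(\A)$, choose a form that does not
vanish at the origin. Its pull-back is a nonzero automorphic form on
$H'(\A)$. The pull-back of a principal series is a multiple of the principal
series with the transported parameter. So this form is an eigenvector for
the system $\eta(x)$, and $\eta$ preserves automorphic systems. We obtain
(i) by applying this to $\hat H_1\to\eta(\hat H_1)Z(\hat H')^0$, for $\hat
H_1$ of maximal rank in $\hat H$.

In (ii), $H'$ is a subgroup of $H$ containing the derived group. Every
cuspidal representation of $H'(\A)$ then occurs in the restriction of a
cuspidal representation of $H(\A)$ (\cite{LS}). A subautomorphic system of
$\hat H'$ is the image of a cuspidal system of a subgroup of maximal rank.
We apply the preceding statement to that subgroup and its inverse image.

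\subsection{Classical groups}

We use the following theorem of Cai, Friedberg and Kaplan \cite{CFK}. Every
cuspidal representation of a split symplectic, special orthogonal or general
spin group has a transfer to a general linear group, for the standard
representation of the dual group. This transfer is compatible with the local
correspondences at the archimedean places and at almost all finite places.
We also use the transfer from $GL(2)\times GL(2)$ to $GL(4)$ of Ramakrishnan
\cite{R}, which has the same properties.

\begin{lem}\label{classical}
The standard representations of $GSp(2n,\C)$ and of $SO(N,\C)$ carry
subautomorphic systems to automorphic systems.
\end{lem}

On a reductive subgroup of maximal rank, the standard representation is a
direct sum of representations of a simple form. Each is a homomorphism as in
Lemma \ref{normal} to a group $GSp(2a)$, $SO(a)$ or $GL(a)$, followed by the
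standard representation of that group. We apply \cite{CFK} to each summand.

\section{Euler products attached to Levi subgroups}

The analytic argument of this section is due to Langlands \cite{L1}, and the
induction to Shahidi \cite{Sh1}. We write them out because we need a form
that is stable under passage to subgroups and that keeps track of $\nu$.

\subsection{Good systems}\label{good}

Let $\E$ be the multiplicative group of meromorphic functions of $s$
generated by the nonzero constants and by the functions $e^{bs}$ and
$1-ae^{bs}$, for $a,b\in\C^\times$. It contains the nonzero rational
functions of $q^{-s}$ and the functions $\tan(\pi(s+t)/2)$. It is stable
under $s\mapsto ks$ for every integer $k\geq1$.

\begin{lem}\label{rational}
A rational function that belongs to $\E$ is constant.
\end{lem}

The divisor $D$ of an element of $\E$ is an integral combination of finitely
many arithmetic progressions $a_k+d_k{\mathbb Z}$, with $d_k\neq0$. Let
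$T_d$ denote translation by $d$. Then $\prod_k(T_{d_k}-1)$ annihilates $D$.
If $D$ has finite support, it is an element of the group ring of the
torsion-free abelian group $\C$. This ring is an integral domain, so $D=0$.

\medskip
Let $y=(c,\nu)$ be a system for $GL(N)$. We assume that the eigenvalues of
$c_v^{\pm1}$ are bounded by a fixed power of $q_v$. This holds for the image
of any subautomorphic system. Put
$$
L^V(s,y)=\prod_{v\notin V}\det(1-c_vq_v^{-s})^{-1},\qquad
P(s,y)=\prod_\tau\det(s+\nu_\tau).
$$
We say that $y$ is \emph{good} if $L^V(s,y)$ and $L^V(s,y^\vee)$ extend
meromorphically to $\C$ and
$$
\Phi(s,y):=\frac{L^V(s,y)\,L^V(-s,y^\vee)}{L^V(1+s,y)\,L^V(1-s,y^\vee)}
\ \in\ \E\cdot P(s,y).\eqno(1)
$$
The condition does not depend on $V$. If two of the systems $y_1$, $y_2$,
$y_1\oplus y_2$ are good, so is the third. Since $P(s,y)$ is monic, Lemma
\ref{rational} gives the following statement.

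\begin{cor}\label{determined}
If $y=(c,\nu)$ is good, the polynomial $P(s,y)$ is determined by $c$.
\end{cor}

\subsection{Good representations}\label{goodrep}

Let $r$ be an irreducible representation of a semisimple Lie algebra $\h$,
which may be zero. Let $\hat H_r$ be the subgroup of $GL(r)$ generated by
the scalars and by $\exp r(\h)$. We say that $r$ is \emph{good} if every
subautomorphic system of $\hat H_r$ is good as a system for $GL(r)$. This
depends only on the subalgebra $r(\h)$. Lemma \ref{normal} gives two rules,
which we shall use without further reference.

(a) Let $R$ be a representation of a reductive group $\hat H$. Suppose that
its irreducible constituents are good as representations of the derived Lie
algebra. Then $R(x)$ is good for every subautomorphic system $x$ of $\hat
H$.

(b) To prove that $r$ is good, we may replace $\hat H_r$ by any reductive
group that maps onto it with a central torus as kernel. For a tensor product
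$r_1\otimes r_2$ we may use $\hat H_{r_1}\times\hat H_{r_2}$. For
$S_n\otimes[m]$ this is $GSpin(2n+1)\times GL(m)$.

\subsection{A lemma on roots}

Let $\g$ be a simple complex Lie algebra, with a Cartan subalgebra and a
base of simple roots. Fix a simple root $\beta$, and grade
$\g=\oplus\g_i$ by the coefficient of $\beta$. The irreducible
representation $\g_1$ of $[\g_0,\g_0]$ will be called a \emph{Langlands
representation}, with ambient algebra $\g$. The next lemma is a split form
of the factorisation of $L$-functions in \cite{A} and \cite[X.4.1.2]{MW}.

\begin{lem}\label{roots}
Let $\h\subset\g_0$ be a reductive subalgebra containing the Cartan
subalgebra. Let $U$ be an irreducible $\h$-submodule of $\g_i$, with
$i\geq1$. Then $U$ is a Langlands representation of the image of $[\h,\h]$.
Its ambient algebra can be taken of dimension less than $\dim\g$, unless
$\h=\g_0$ and $i=1$.
\end{lem}

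Let $\Delta'$ be a base of the roots of $\h$, and let $\beta'$ be the lowest
weight of $U$. It is a root of $\g$. For $\alpha\in\Delta'$ the difference
$\beta'-\alpha$ is not a root, since the root vector of $-\alpha$ kills that
of $\beta'$. The set $\Delta'\cup\{\beta'\}$ is linearly independent,
because $i\neq0$. The root vectors attached to these roots and to their
opposites therefore generate a semisimple subalgebra with base
$\Delta'\cup\{\beta'\}$. Let $\g'$ be its simple factor containing $\beta'$,
graded by the coefficient of $\beta'$. Then $\g'_1=U$, and the simple
factors of $\h$ that do not lie in $\g'$ act trivially on $U$. If $\g'=\g$,
then $i=1$ and the roots of $\g_0$ are those of $\h$.

\subsection{The constant term}

\begin{prop}\label{langlands}
Every Langlands representation is good.
\end{prop}

We use induction on the dimension of the ambient algebra $\g$. Let $\hat G$
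be the adjoint group of $\g$, and $\hat M$ its Levi subgroup with Lie
algebra $\g_0$. This group acts faithfully on $\g_1$, and its centre acts by
all the scalars. So $\hat M=\hat H_r$ for $r=\g_1$.

Let $x$ be a subautomorphic system of $\hat M$, and let $y_i$ be its image
in $GL(\g_i)$. By Lemma \ref{roots} and the induction hypothesis, $y_i$ is
good for $i\geq2$. For the same reason $y_1$ is good if $x$ comes from a
proper subgroup. We may therefore assume that $x$ is the system of a
cuspidal representation $\sigma$ of $M(\A)$.

The group $G$ is simply connected and $M$ is a maximal Levi subgroup of it.
Let $\varpi$ be the character of $M$ dual to the central cocharacter of
$\hat M$ that acts on $\g_i$ by $t^i$. Put
$\sigma_s=\sigma\otimes|\varpi|^s$. Let $Q$ be the parabolic subgroup with
Levi factor $M$ whose coroots outside $M$ are the roots of
$\oplus_{i>0}\g_i$, and let $\bar Q$ be its opposite. The global
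intertwining operators between the representations induced from $\sigma_s$
are meromorphic in $s$ and satisfy
$$
M_{Q|\bar Q}(s)\,M_{\bar Q|Q}(s)=1\eqno(1)
$$
(\cite[IV.1.10]{MW2}). Take $V$ large. On vectors that are spherical outside
$V$, the formula of Gindikin and Karpelevich gives
$$
M_{\bar Q|Q}(s)=\prod_{i\geq1}\frac{L^V(is,y_i)}{L^V(1+is,y_i)}\
\bigotimes_{v\in V}J_{\bar Q|Q}(\sigma_{v,s})\eqno(2)
$$
for ${\rm Re}\,s$ large. There is the same formula for $M_{Q|\bar Q}(s)$,
with $(-s,y_i^\vee)$ in place of $(s,y_i)$ in the Euler products.

The local operators $J$ are meromorphic and not identically zero. The
factors of (2) with $i\geq2$ are meromorphic. Hence
$L^V(s,y_1)/L^V(1+s,y_1)$ is meromorphic on $\C$. Starting from the
half-plane of convergence and moving to the left by steps of length $1$, we
continue $L^V(s,y_1)$. The same applies to $y_1^\vee$.

Let $j_v(s)$ be the scalar $J_{Q|\bar Q}(\sigma_{v,s})J_{\bar
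Q|Q}(\sigma_{v,s})$. Equation (1) becomes
$$
\prod_{i\geq1}\Phi(is,y_i)\ \prod_{v\in V}j_v(s)=1.\eqno(3)
$$
For finite $v$, $j_v$ is a nonzero rational function of $q_v^{-s}$
(\cite[IV.3]{W}), so it lies in $\E$.

For archimedean $v$, embed $\sigma_v$ in a principal series of the split
group $M(F_v)$, induced from a character $\mu$. Then $j_v$ is the product,
over the roots $\alpha$ of the unipotent radical of $Q$, of the analogous
scalars for $SL(2)$ and the characters
$(\mu|\varpi|^s)\circ\alpha^\vee$. Up to nonzero constants these scalars are
as follows:
$$
t^{-1}\tan(\pi t/2)^{\pm1}\ \hbox{ for the character }|\cdot|^t{\rm
sgn}^\epsilon\hbox{ of }{\mathbb R}^\times,\qquad
(ab)^{-1}\ \hbox{ for the character }z^a\bar z^b\hbox{ of }\C^\times.
$$
Suppose that $\alpha^\vee$ is a root of $\g_i$. Then the exponents $t$, or
$a$ and $b$, are the numbers $is+\langle\alpha^\vee,\nu_\tau\rangle$ for the
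embeddings $\tau$ above $v$. It follows that
$$
\prod_{v\in V}j_v(s)\in\E\cdot\prod_{i\geq1}P(is,y_i)^{-1}.
$$
Insert this in (3) and remove the factors with $i\geq2$, which are good.
This gives \ref{good}(1) for $y_1$.

\subsection{The list that we shall use}\label{list}

Removing one vertex from a Dynkin diagram gives the following Langlands
representations.
\begin{center}
\begin{tabular}{ll}
representation & ambient algebra\\ \hline
$[k]\otimes[l]\otimes[m]$, with $\frac1k+\frac1l+\frac1m>1$ & type $A$, $D$ or $E$\\
standard representation of $B_n$, $C_n$, $D_n$ & $B_{n+1}$, $C_{n+1}$, $D_{n+1}$\\
$\Lambda^2[n]$ & $D_n$\\
$\Lambda^2[4]\otimes[m]$,\quad $S_4^\pm\otimes[m]$ & $D_{m+3}$,\quad $D_{m+4}$\\
$S_5^\pm$,\quad $S_5^\pm\otimes[2]$ & $E_6$,\quad $E_7$\\
$S_6^\pm$,\quad $S_7^\pm$ & $E_7$,\quad $E_8$\\
$27$ of $E_6$,\quad $56$ of $E_7$ & $E_7$,\quad $E_8$
\end{tabular}
\end{center}
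For $S_4^\pm$ we have used triality. Let $\Lambda_0^2$ denote the nontrivial
constituent of the exterior square of the standard representation of
${\mathfrak{sp}}(2n)$, for $n\geq2$.

\begin{cor}\label{more}
(i) The adjoint representation of ${\mathfrak{sl}}(n)$ is good.

(ii) The representation $\Lambda^2_0$ is good.

(iii) If $[2n]\otimes r$ is good, so is the tensor product of $r$ with the
standard representation of ${\mathfrak{sp}}(2n)$.
\end{cor}

For (i), take a subautomorphic system $(y,\chi)$ of $GL(n)\times GL(1)$. The
system $y\otimes(y^\vee\otimes\chi)$ is good, and it equals $({\rm
Ad}\,y\otimes\chi)\oplus\chi$. For (ii), take a subautomorphic system of
$GSp(2n)\times GL(1)$. By Lemma \ref{classical} its first component gives an
automorphic system $y$ of $GL(2n)$. Every twist of $\Lambda^2y$ by a
character is good, and we remove from it a summand of dimension $1$. Part
(iii) follows at once from Lemma \ref{classical}.

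\section{Use of the stabilisation}

\subsection{Reminder of the spectral identity}\label{reminder}

In this section $V$ is a large finite set of places, and the first component
of a system is given at every place outside $V$. Only finitely many groups
occur in each argument, and we take $V$ large enough for all of them. As in
\cite{MW}, infinitesimal characters are taken trivial on the real split
component of the centre. This is achieved by a twist in the centre of the
dual group, which does not affect our statements. Also as in \cite{MW}, a
group or twisted space stands for the $K$-space that contains it. The other
components are inner forms.

Let $\tilde G$ be a twisted space, with trivial character $\omega$. For a
system $x=(c^V,\nu)$, let $I_x^{\tilde G}$ be the distribution ${\rm
tr}\,\pi^{\tilde G}_{disc,\nu}(c^V)$ on $\tilde G(F_V)$. Let $S^{G'}_{x'}$ be
its stable analogue for an endoscopic datum. The theorem of \cite[X.8.1]{MW}
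states that
$$
I^{\tilde G}_x(f)=\sum_{{\bf G}'}i(\tilde G,{\bf G}')\sum_{x'\mapsto x}
S^{G'}_{x'}(f^{{\bf G}'}).\eqno(1)
$$
Here ${\bf G}'$ runs over the relevant elliptic data unramified outside $V$,
and the constants are positive. The left side is a combination of twisted
characters of automorphic representations with system $x$
(\cite[X.5.1]{MW}). When $\tilde G=G$, it is the character of the part of
the discrete spectrum with system $x$, plus terms induced from the discrete
spectrum of proper Levi subgroups.

Suppose that $\tilde G=G$. Each datum ${\bf G}'$ determines an automorphic
character $\omega_\sharp^{{\bf G}'}$ of $G_{ad}(\A)$. The group
$G_{ad}(F_V)$ acts on $I^G_x$ by conjugation, through a finite quotient. Let
$I_x^{G,1}$ be the average of the conjugates. The theorem of
\cite[X.8.2]{MW}, for the trivial character, states that
$$
I^{G,1}_x(f)=\sum_{{\bf G}':\ \omega_\sharp^{{\bf G}'}=1}i(G,{\bf G}')
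\sum_{x'\mapsto x}S^{G'}_{x'}(f^{{\bf G}'}).\eqno(2)
$$
If $G$ is quasi-split, the term $G'=G$ on the right is $S_x^G(f)$.

\subsection{Reduction to split groups}

The following computation appears, in local form, in the proof of the lemma
of \cite[X.6.1]{MW}.

\begin{lem}\label{split}
Let $G$ be an inner form of a split group, and let ${\bf G}'=(G',{\mathcal
G}',s)$ be a datum with $\omega_\sharp^{{\bf G}'}=1$. Then ${\mathcal
G}'=\hat G'\times W_F$. In particular $G'$ is split, and $x'\mapsto x$ is
the map induced by the inclusion $\hat G'\subset\hat G$.
\end{lem}

Let $(g(w),w)\in{\mathcal G}'$. Lift $s$ and $g(w)$, modulo the centre, to
elements $s_{sc}$ and $g_{sc}(w)$ of $\hat G_{sc}$. Their commutator is a
cocycle with values in $Z(\hat G_{sc})$, and its class defines
$\omega_\sharp^{{\bf G}'}$. The Galois action on $\hat G$ is trivial. So the
cocycle is a homomorphism, and it is trivial when the character is trivial.
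Thus $g_{sc}(w)$ centralises $s_{sc}$. This centraliser is connected, whence
$g(w)\in\hat G'$.

\begin{prop}\label{sub}
Let $H$ be a split group.

(i) If $S_x^H\neq0$, then $x$ is subautomorphic.

(ii) If $x$ does not come from a proper subgroup, then $S_x^H$ is the
average of the conjugates, under $H_{ad}(F_V)$, of the character of the part
of the discrete spectrum with system $x$.

(iii) The system of an automorphic representation of any inner form of $H$
is subautomorphic.
\end{prop}

We argue by induction on $\dim H$, and apply \ref{reminder}(2) to $H$. By
Lemma \ref{split}, the terms other than $S_x^H$ belong to split groups whose
duals are proper subgroups of maximal rank. By induction they vanish, unless
$x$ comes from a proper subgroup. The same is true of the terms of $I^H_x$
induced from proper Levi subgroups. This proves (ii), and (i) follows.

Let $G$ be an inner form of $H$, and $x$ the system of an automorphic
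representation of $G$. If $x$ is the image of the system of an automorphic
representation of a proper Levi subgroup of $G$, we apply the induction
hypothesis to that Levi subgroup. Otherwise $x$ is the system of a cuspidal
representation. On the component $G$, the distribution $I_x^{G,1}$ is then a
nonempty combination of unitary characters with positive coefficients, so it
is not zero. Some term on the right of \ref{reminder}(2) is therefore
nonzero. Lemma \ref{split} and (i) give (iii).

\subsection{Three twisted spaces}\label{three}

Let $\hat G^+$ be one of the groups in the table below. Let $\hat\theta$ be
its pinned automorphism of order $2$, $3$, $2$ respectively. In the last
case $\hat\theta$ fixes the central $GL(1)$, and $n\geq3$. Let $\hat G$ be
the group of fixed points. We denote by $\tilde G^+=G^+\theta$ the
corresponding split twisted space. The element $\hat\theta$ defines its
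\emph{principal} endoscopic datum ${\bf G}$, whose group is $G$.
\begin{center}
\begin{tabular}{lll}
$\hat G^+$ & $\hat G$ & the other groups $\hat G'$\\ \hline
$E_6$, simply connected & $F_4$ & types $C_4$, $B_3A_1$, $A_2A_2$, $A_3A_1$\\
$Spin(8)$ & $G_2$ & types $A_2$, $A_1A_1$\\
$GSpin(2n+2)$ & $GSpin(2n+1)$ & $(GSpin(2a+1)\times GSpin(2b+1))/GL(1)$,\\
&& with $a,b\geq1$ and $a+b=n$
\end{tabular}
\end{center}

\begin{lem}\label{data}
Every elliptic datum of $\tilde G^+$ satisfies ${\mathcal G}'=\hat G'\times
W_F$. Apart from the principal datum, the groups $\hat G'$ are those of the
last column.
\end{lem}

Let $\hat s\in\hat G^+\hat\theta$ be the semisimple element of the datum.
Its commutator with ${\mathcal G}'$ is a locally trivial cocycle with values
in $Z(\hat G^+)$. Since the Galois action is trivial, this cocycle is
trivial. The centraliser of $\hat s$ is connected by Steinberg's theorem:
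the derived group is simply connected, and the connected centre is fixed by
$\hat\theta$. This proves the first assertion.

Ellipticity now means that the centraliser is semisimple modulo the centre
of $\hat G^+$. Modulo that centre, such classes $\hat s$ correspond to the
vertices of the twisted affine diagram $E_6^{(2)}$, $D_4^{(3)}$ or
$D_{n+1}^{(2)}$, up to its symmetries. The type of the centraliser is
obtained by deleting the vertex (\cite{Re}). This gives the table.

\subsection{Surjectivity of the principal transfer}

Fix a place $v$. We write $I$ and $SI$ for the spaces of orbital integrals
and of stable orbital integrals. We recall two results of
\cite[I.4.2, I.4.11--4.15]{MW}. For $K$-finite functions at the archimedean
places, see \cite[IV.3.4--3.5]{MW}.

First, constant terms define a finite filtration of $I(\tilde G^+(F_v))$.
Its graded space is the sum of the spaces $I_{cusp}(\tilde M^+)^{W(\tilde
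M^+)}$, over the classes of Levi spaces. Similarly, the graded space of
$SI(G(F_v))$ embeds in the sum of the spaces $SI_{cusp}(M)^{W(M)}$. Transfer
commutes with constant terms.

Second, transfer is an isomorphism of $I_{cusp}(\tilde M^+)$ onto the sum of
the spaces $SI_{cusp}({\bf M}')^{Aut({\bf M}')}$, over the relevant elliptic
data of $\tilde M^+$.

\begin{lem}\label{onto}
The map $f\mapsto f^{\bf G}$ from $I(\tilde G^+(F_v))$ to $SI(G(F_v))$ is
surjective.
\end{lem}

The standard Levi subgroups $M$ of $G$ correspond bijectively to the
$\theta$-stable standard Levi subgroups $M^+$ of $G^+$. Here $M$ is the
group of the principal datum ${\bf M}$ of $\tilde M^+$. The Weyl group of
$G$ is the group of $\theta$-fixed elements in that of $G^+$. So the
bijection respects conjugacy, and $W(M)=W(\tilde M^+)$. By the two results
above, and by averaging over $W(M)$, it is enough to check that $Aut({\bf
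M})$ acts trivially on $SI(M(F_v))$.

An automorphism of ${\bf M}$ is an element $m\in\hat M^+$ with
$m\hat\theta(m)^{-1}\in Z(\hat M^+)$. Its image in the adjoint group of
$\hat M^+$ is fixed by $\hat\theta$. The fixed points of a pinned
automorphism of an adjoint group form a connected group, so $m\in Z(\hat
M^+)\hat M$. The elements of $\hat M$ act trivially. An element of $Z(\hat
M^+)$ is fixed by the Galois group, so it acts by a scalar. This scalar is
$1$, because transfers are invariant under $Aut({\bf M})$ and are not all
zero.

\subsection{The alternative}

\begin{prop}\label{alternative}
Let $x$ be a subautomorphic system of $\hat G$, and let $x^+$ be its image
in $\hat G^+$. Then $x^+$ is the image of a subautomorphic system of one of
the following groups:

(A) the group $\hat G^+$ itself;

(B) a proper reductive subgroup of maximal rank of $\hat G$;

(C) a group $\hat G'$ in the last column of the table of \ref{three}.
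\end{prop}

Suppose that none of the three holds. Consider \ref{reminder}(1) for $\tilde
G^+$ and $x^+$. The left side is zero. Indeed, otherwise $x^+$ would be the
system of an automorphic representation of an inner form of $G^+$, and
Proposition \ref{sub}(iii) would give (A). The terms of the non-principal
data are zero, by Lemma \ref{data}, Proposition \ref{sub}(i) and the failure
of (C). Hence the stable distribution
$$
S=\sum_{x'\mapsto x^+}S^G_{x'}
$$
vanishes on every function $f^{\bf G}$. By Lemma \ref{onto}, $S=0$.

Since (B) fails, no $x'$ in this sum comes from a proper subgroup. By
Proposition \ref{sub}(ii), $S$ is a combination of unitary characters with
positive coefficients. The system $x$ is subautomorphic and does not come
from a proper subgroup, so it is the system of a cuspidal representation of
$G(\A)$. The combination is therefore not empty, and $S$ is positive on a
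suitable function $h*h^*$. This is a contradiction.

\section{The spin representations}

\subsection{The three possibilities}\label{spinthree}

Let $x$ be a subautomorphic system of $GSpin(2n+1)$, with $n\geq3$. Then
$S_n(x)=S_{n+1}^+(x^+)$. A proper reductive subgroup of maximal rank of
$GSpin(2n+1)$ is contained in the inverse image of $SO(2a+1)\times
SO(2n-2a)$, for some $a$ with $0\leq a<n$. Proposition \ref{alternative}
therefore shows that $S_n(x)$ is obtained from a subautomorphic system
through one of the following representations:
\begin{center}
\begin{tabular}{ll}
(A) & $S^+_{n+1}$;\\
(B) & $(S_a\otimes S^+_{n-a})\oplus(S_a\otimes S^-_{n-a})$, with $0\leq a<n$;\\
(C) & $S_a\otimes S_b$, with $a,b\geq1$ and $a+b=n$.
\end{tabular}
\end{center}
Here $S_0=[1]$. In case (C), Lemma \ref{normal}(ii) gives subautomorphic
systems $x_a$ of $GSpin(2a+1)$ and $x'_b$ of $GSpin(2b+1)$ such that
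$$
S_n(x)=S_a(x_a)\otimes S_b(x'_b),\qquad
1\oplus\vect(x)=\vect(x_a)\oplus\vect(x'_b).\eqno(1)
$$
By Lemmas \ref{normal} and \ref{classical}, the three systems $\vect(x)$,
$\vect(x_a)$ and $\vect(x'_b)$ are automorphic.

\subsection{A cancelling term is degenerate}\label{degenerate}

For $a\leq2$ the system $S_a(x_a)$ is automorphic on $GL(2^a)$, by Lemma
\ref{classical}.

\begin{lem}\label{deg}
In case (C), suppose that $a,b\leq2$. Then at least one of the systems
$S_a(x_a)$ and $S_b(x'_b)$ is not cuspidal.
\end{lem}

By \ref{spinthree}(1) and \cite{JS}, the trivial character is one of the
cuspidal summands of $\vect(x_a)$ or of $\vect(x'_b)$. By symmetry we may
assume the former. Suppose that $S_a(x_a)$ is the system of a cuspidal
representation $\Sigma$. After a twist we may take $\Sigma$ unitary.

If $a=1$, then $\vect(x_a)$ is the system of the adjoint lift of $\Sigma$.
This lift has no trivial summand \cite{GJ}.

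If $a=2$, let $\omega$ be the character given by the similitude factor of
$x_a$. Then
$$
\Lambda^2\Sigma\otimes\omega^{-1}=1\oplus\vect(x_a)
$$
contains the trivial character twice. By Kim's theorem \cite{K}, the
cuspidal summands of $\Lambda^2\Sigma$ are unitary. Their partial
$L$-functions do not vanish at $s=1$, so
$L^V(s,\Sigma,\Lambda^2\otimes\omega^{-1})$ has a pole of order at least $2$
there. The function $L^V(s,\Sigma,{\rm Sym}^2\otimes\omega^{-1})$ does not
vanish at $s=1$ (\cite{Sh2}). But the product of these two functions is
$L^V(s,\Sigma\times\Sigma\omega^{-1})$, whose pole is at most simple. In
both cases we have a contradiction.

\subsection{The induction on the rank}

\begin{prop}\label{spin}
The following representations are good:

(i) $S_n\otimes[m]$ for $n\leq2$ and every $m$, and $S_3\otimes[m]$ for
$m\leq4$;

(ii) $S_4\otimes[m]$ for $m\leq2$;

(iii) $S_5$.
\end{prop}

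The cases $n\leq2$ are contained in \ref{list} and Corollary
\ref{more}(iii). By that corollary we may also replace a factor $S_2$ by
$[4]$ in what follows. For $n\geq3$, take a subautomorphic system $(x,y)$ of
$GSpin(2n+1)\times GL(m)$. We examine $S_n(x)\otimes y$ in each case of
\ref{spinthree}.

\emph{Let $n=3$ and $m\leq4$.} Case (A) gives $S_4^+\otimes[m]$. Case (B)
gives $[4]\otimes[m]$ or $[2]\otimes[2]\otimes[m]$. These are on the list of
\ref{list}. In case (C) we have the tensor product of $y$ with automorphic
systems of $GL(2)$ and $GL(4)$. By Lemma \ref{deg}, one of the last two is a
direct sum of automorphic systems of smaller dimension. The product is then
a sum of systems of type $[1]\otimes[4]\otimes[m]$, or of type
$[2]\otimes[k]\otimes[m]$ with $k\leq3$. They are on the list, because
$\frac12+\frac13+\frac14>1$.

\emph{Let $n=4$ and $m\leq2$.} Case (A) gives $S_5^+\otimes[m]$. Case (B)
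gives, for $a=0,1,2,3$,
$$
S_4^\pm\otimes[m],\qquad[2]\otimes[4]\otimes[m],\qquad
[4]\otimes[2]\otimes[m],\qquad S_3\otimes[m].
$$
These are good, by the list and by (i). Case (C) with $\{a,b\}=\{1,3\}$
gives $S_3\otimes[2]\otimes[m]$. The tensor product of the last two systems
is automorphic on $GL(2m)$, by \cite{R} when $m=2$, and (i) applies. In case
(C) with $a=b=2$, Lemma \ref{deg} leaves systems of type
$[k]\otimes[4]\otimes[m]$ with $k\leq3$. They are on the list.

\emph{Let $n=5$ and $m=1$.} Case (A) gives $S_6^+$. Case (B) gives, for
$a=0,\dots,4$,
$$
S_5^\pm,\qquad[2]\otimes S_4^\pm,\qquad[4]\otimes[4],\qquad
S_3\otimes[2],\qquad S_4.
$$
Case (C) gives $[2]\otimes S_4$ or $[4]\otimes S_3$. All of these are good,
by the list, (i) and (ii).

\begin{prop}\label{six}
Let $x$ be a subautomorphic system of $GSpin(13)$ such that $\vect(x)$ is
cuspidal. Then $S_6(x)\otimes\chi$ is good for every id\`ele class character
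$\chi$.
\end{prop}

The system $1\oplus\vect(x)$ has exactly two cuspidal summands, of
dimensions $1$ and $13$. In case (B), it would be a direct sum of
automorphic systems of dimensions $1$, $2a+1$ and $12-2a$. In case (C), it
would be a direct sum of two automorphic systems of dimension at least $3$.
Both contradict \cite{JS}. So we are in case (A), and $S_7^+$ is on the
list.

\section{The groups $F_4$ and $G_2$}

\subsection{The representation of dimension $26$}

\begin{prop}\label{f4}
The representation of dimension $26$ of $F_4$ is good.
\end{prop}

Let $(x,\chi)$ be a subautomorphic system of $F_4\times GL(1)$. The
representation $27$ of $E_6$ restricts to $1\oplus26$ on $F_4$. It is
therefore enough to prove that $27(x^+)\otimes\chi$ is good. We apply
Proposition \ref{alternative}. Case (A) is settled by Proposition
\ref{langlands}.

By the theorem of Borel and de Siebenthal, a proper reductive subgroup of
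maximal rank of $F_4$ lies in a subgroup of type $B_4$, $C_3A_1$ or
$A_2A_2$. For these groups, and for those of case (C), the restriction of
$27$ is as follows. We write ${\rm std}$ for a standard representation and
${\rm ad}[m]$ for the adjoint representation of ${\mathfrak{sl}}(m)$.
\begin{center}
\begin{tabular}{lll}
case & group & restriction of $27$\\ \hline
(B) & $B_4$ & $1\oplus1\oplus{\rm std}\oplus S_4$\\
(B) & $C_3A_1$ & $1\oplus\Lambda_0^2\oplus({\rm std}\otimes[2])$\\
(B), (C) & $A_2A_2$ & $1\oplus{\rm ad}[3]\oplus([3]\otimes[3])\oplus([3]\otimes[3])^\vee$\\
(C) & $C_4$ & $\Lambda_0^2$\\
(C) & $B_3A_1$ & $1\oplus{\rm std}\oplus{\rm ad}[2]\oplus(S_3\otimes[2])$\\
(C) & $A_3A_1$ & ${\rm ad}[4]\oplus(\Lambda^2[4]\otimes[2])$
\end{tabular}
\end{center}
The last four lines, in case (C), are obtained through the inclusions of
these groups in $A_2A_2A_2$, $E_6$, $D_5$ and $A_5A_1$ respectively. Each
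irreducible summand in the table is good, by Proposition \ref{langlands},
Corollary \ref{more} and Proposition \ref{spin}. Rule (a) of \ref{goodrep}
completes the proof.

\subsection{The representation of dimension $7$}

The meromorphic continuation is known in this case \cite{Se}. For Theorem
\ref{thmB} we also need the equation \ref{good}(1).

\begin{prop}\label{g2}
The representation of dimension $7$ of $G_2$ is good.
\end{prop}

The standard representation of $Spin(8)$ restricts to $1\oplus7$ on $G_2$,
and it is good. This settles case (A) of Proposition \ref{alternative}. In
case (B) the subgroup lies in a group of type $A_2$ or $A_1A_1$. The
restrictions are $1\oplus1\oplus[3]\oplus[3]^\vee$ and $1\oplus{\rm
ad}[2]\oplus([2]\otimes[2])$. In case (C) the restrictions are ${\rm ad}[3]$
and again $1\oplus{\rm ad}[2]\oplus([2]\otimes[2])$. All the summands are
good.

\section{End of the proofs}

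\subsection{Proof of Theorem \ref{thmA}}

Every form of $F_4$ is inner. In each case of the theorem, the system $x$ of
$\pi$ is thus subautomorphic, by Proposition \ref{sub}(iii). The system
$r(x)\otimes\chi$ is good, by Proposition \ref{f4}, \ref{spin} or \ref{six}
respectively. So its Euler product is meromorphic when the set of omitted
places is large enough. The finitely many remaining Euler factors are
meromorphic as well. The assertion on $GSp(8)\times GL(2)$ is Proposition
\ref{spin}(ii).

\subsection{Proof of Theorem \ref{thmB}}

Since the centre of $G$ is connected, the derived group of $\hat G$ is
simply connected. Each of its simple factors has a nontrivial good
representation. For the classical types and for $E_6$ and $E_7$ one is given
in \ref{list}. For $F_4$ and $G_2$ we use Propositions \ref{f4} and
\ref{g2}. These representations extend to $\hat G$. Let $R$ be the sum of
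such extensions and of a basis of the characters of $\hat G$. Its weights
span the dual of a Cartan subalgebra.

Let $x=(c,\nu)$ be the system of an automorphic representation of $G(\A)$.
By Proposition \ref{sub}(iii), $x$ is subautomorphic, and so $R(x)$ is good.
By Corollary \ref{determined}, the polynomial
$$
P(s,R(x))=\prod_\tau\det\bigl(s+R(\nu_\tau)\bigr)
$$
depends only on $c$. Its degree is $d=[F:{\mathbb Q}]\dim R$. Represent each
$\nu_\tau$ in the Cartan subalgebra. Every weight of $R$ then takes on
$\nu_\tau$ one of at most $d$ values that depend only on $c$. There are at
most $d^{\,{\rm rank}\,G}$ possibilities for each $\nu_\tau$, which proves
the theorem.

The constituents of $\pi^G_{disc,\nu}(c^V)$ are automorphic. So this
representation is zero for all but finitely many $\nu$. For fixed $\nu$ and
fixed level it has finitely many constituents, by Harish-Chandra's
finiteness theorem. This gives the two consequences stated in the
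introduction.

\subsection{What remains}

For a general representation of $GSp(12)$, case (C) of \ref{spinthree}
produces $S_1\otimes S_5$, $S_2\otimes S_4$ and $S_3\otimes S_3$.
Proposition \ref{spin} does not cover these. For $GSp(14)$ and beyond, the
half-spin representation of case (A) is no longer on Langlands' list. The
group $E_8$ is neither a Levi subgroup nor the fixed group of a diagram
automorphism of a larger simple group, so the argument has no starting point
there.

At the finite places we have used only that the factors $j_v$ lie in $\E$. A
bound on the ramification would require finer information on these factors,
and a way of following it through Proposition \ref{alternative}. The finite
length of $\pi^G_{disc,\nu}(c^V)$ for a fixed $\nu$ is not proved here.

\end{document}
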